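\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Polynomial bounds for the mass-critical NLS]
{Polynomial spacetime bounds for the mass-critical nonlinear Schr\"odinger equation with radial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55}

\begin{abstract}
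We prove that radial solutions of the defocusing equation $iu_t+\Delta u=|u|^{4/n}u$ in dimensions $n\geq2$ obey global spacetime bounds that are polynomial in the mass. For $n\geq4$ they obey the linear Strichartz inequality $\|u\|_{L^{2(n+2)/n}_{t,x}}\leq C_n\|u(0)\|_{L^2_x}$, however large the data. For the focusing equation we obtain a bound that is polynomial in the reciprocal of the distance to the ground state mass. The proof uses no compactness. It rests on a scale-invariant Morawetz functional which is bounded by the mass alone.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The mass-critical nonlinear Schr\"odinger equation}

Let $n\geq2$ and write $p:=2/n$. This paper concerns the equation
\begin{equation}\label{nls}
iu_t+\Delta u=\mu F(u),\qquad F(u):=|u|^{2p}u,
\end{equation}
on $\R^n$, in its defocusing ($\mu=+1$) and focusing ($\mu=-1$) forms. A \emph{solution} is a function which lies in $C^0_tL^2_x\cap L^{2+2p}_{t,x}$ on compact time intervals and satisfies Duhamel's formula. Its conserved \emph{mass} and its \emph{scattering size} are
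$$
M(u):=\int_{\R^n}|u(t,x)|^2\,dx,\qquad S(u):=\iint|u(t,x)|^{2+2p}\,dx\,dt,
$$
where time runs over the maximal lifespan. Neither quantity changes under the scaling $u\mapsto\lambda^{n/2}u(\lambda^2t,\lambda x)$. If $S(u)$ is finite, then $u$ is global and scatters, meaning that $e^{-it\Delta}u(t)$ converges in $L^2_x$ as $t\to\pm\infty$. The Strichartz inequality for free waves reads
\begin{equation}\label{linear}
S(u)\lesssim M(u)^{1+2/n},
\end{equation}
and it persists for solutions of \eqref{nls} of small mass; see \cite{caz}.

For large mass, Tao, Visan and Zhang \cite{tvz} proved global well-posedness and scattering for the defocusing equation with radial data when $n\geq3$. The form in which they prove this \cite[Theorem 3.1]{tvz} is that
$$
A(m):=\sup\{S(u):\ u\text{ a radial solution with }\mu=+1,\ M(u)\leq m\}
$$
is finite for every $m$. Killip, Tao and Visan \cite{ktv} treated $n=2$. That paper and the work of Killip, Visan and Zhang \cite{kvz} also cover radial focusing solutions with $M(u)<M(Q)$, where the ground state $Q$ is the positive radial $H^1$ solution of $\Delta Q+F(Q)=Q$. Dodson \cite{d3,d2,d1,df} then removed the symmetry assumption, for both signs and in every dimension.

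All of these proofs argue by contradiction from a minimal blowup solution, and they give no rate of growth for $A(m)$. Wang \cite{wang} has recently found a direct proof for the defocusing equation with $n=2$, but its parameters depend on the frequency profile of the datum and not only on its mass. Precise information on the largest scattering size is available for small mass \cite{dmr}, and near the ground state for focusing equations that are mass-supercritical \cite{dm,ma}. To our knowledge no explicit bound for $A(m)$ at large $m$ has been obtained in any dimension.

\subsection{Main results}

We show that $A(m)$ grows polynomially, and that in high dimensions \eqref{linear} needs no smallness assumption.

\begin{theorem}\label{main}
Let $n\geq2$ and $\mu=+1$, and let $u_0\in L^2(\R^n)$ be radial with mass $M$. Then the solution of \eqref{nls} with $u(0)=u_0$ is global, scatters, and satisfies
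$$
S(u)\leq C_n\begin{cases}
M^{1+2/n},& n\geq4,\\
M^{5/3}+M^{7/4},& n=3,\\
M^{2}+M^{5/2},& n=2.
\end{cases}
$$
In particular, $\|u\|_{L^{2(n+2)/n}_{t,x}(\R\times\R^n)}\lesssim\|u_0\|_{L^2_x}$ when $n\geq4$.
\end{theorem}

\begin{theorem}\label{mainfoc}
Let $n\geq2$, $\mu=-1$ and $0<\eps<1$, and let $u_0\in L^2(\R^n)$ be radial with $M(u_0)\leq(1-\eps)M(Q)$. Then the solution is global, scatters, and satisfies $S(u)\leq C_n\eps^{-5/2}$.
\end{theorem}

In both theorems power growth is the true behaviour.

\begin{proposition}[Lower bounds]\label{lower}
We have $A(m)\gtrsim m^{1+1/n}$ for $m\geq M(Q)$. For $0<\eps\leq\frac12$ there is a radial focusing solution of mass $(1-\eps)M(Q)$ with $S(u)\gtrsim\eps^{-1/2}$.
\end{proposition}

Thus $m^{1+1/n}\lesssim A(m)\lesssim m^{1+2/n}$ for large $m$ when $n\geq4$.

The Morawetz estimate of \cite{tvz} is truncated at a fixed frequency, so it has to be supplemented by a compactness reduction and by an argument excluding frequency cascades. We truncate the virial identity instead, in the dilation generator $x\cdot\xi$, at a large dimensionless height $R$. The resulting functional is scale-invariant and bounded by the mass, and it sees all scales at once. The truncation creates an error which, where $|x|^n|u|^2\lesssim M$, is smaller than the kinetic term by a factor $M^{2/n}/R$. The remaining error comes from thin shells of high density. We control it with a two-particle functional, built from the angular momentum in the plane of the two radii. The two functionals together are monotone as soon as $R$ exceeds a power of $M$, and this gives $S(u)\lesssim RM$.

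Several ingredients have precedents. Soffer \cite{soffer} showed that the hyperbolic tangent of a small multiple of the dilation generator has a positive commutator with $-\Delta$. Liu and Soffer \cite{ls} applied functions of this generator to radial nonlinear problems under an a priori $H^1$ bound. Our kinetic term is a relative of the weighted Strichartz norm of Vilela \cite{vilela} used in \cite{tvz}. Interaction Morawetz inequalities are due to Colliander, Keel, Staffilani, Takaoka and Tao \cite{ckstt}, and the use of them to control derivatives of the density comes from Planchon and Vega \cite{pv} and from Colliander, Grillakis and Tzirakis \cite{cgt}. Ifrim and Tataru \cite{it} used localized versions to absorb nonlinear errors. The new point here is that such functionals can be chosen so as to be monotone along the nonlinear flow at the level of $L^2$, for data of any mass.

Radial symmetry is essential to the argument, since it confines concentration to the origin and to spheres centered there. We obtain no rate in Dodson's nonradial theorems. We also do not determine the optimal exponents within the ranges left by Proposition \ref{lower}.

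\section{Notation and basic estimates}

Implied constants, and the constants $c,C>0$, depend only on $n$. All functions on $\R^n$ are radial, and we integrate them against $r^{n-1}dr$, omitting the area of the sphere. We write $\langle f,g\rangle:=\int\bar fg$ and $U_hf(x):=e^{nh/2}f(e^hx)$. For functions on $\R$ we use the unitary Fourier transform, and we set $\delta_sf(y):=f(y+s)-f(y)$.

The following facts are standard; see \cite{caz,kv} for the first three and \cite{weinstein} for the last.

\begin{proposition}[Standard theory]\label{standard}\leavevmode
\begin{itemize}
\item[(i)] Solutions of sufficiently small mass obey \eqref{linear}.
\item[(ii)] If $u_0\in H^2$ is radial, and $M(u_0)<M(Q)$ in the focusing case, then the solution is global, radial, and lies in $C^0_tH^2_x\cap C^1_tL^2_x$. We call such solutions \emph{regular}.
\item[(iii)] If $u_j(0)\to u(0)$ in $L^2$, then $u_j\to u$ in $L^{2+2p}_{t,x}$ on each compact subinterval of the lifespan of $u$.
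\item[(iv)] For $f\in H^1$ we have
$$\frac1{1+p}\int|f|^{2+2p}\leq\Bigl(\frac{M(f)}{M(Q)}\Bigr)^p\int|\nabla f|^2,$$
with equality for $f=Q$.
\end{itemize}
\end{proposition}

We work in the variable $y=\log r$. To a radial $u\in H^1$ we associate
$$
w(y):=e^{ny/2}u(e^y),\qquad\rho:=|w|^2,\qquad\phi:=e^{-y}w,\qquad q:=e^{-y}\rho,
$$
$$
\zeta(y):=e^{ny/2}(\partial_ru)(e^y)=\phi'(y)-\tfrac{n-2}2\phi(y).
$$
The dilation $U_h$ translates $w$ by $h$, and
$$
M(u)=\int\rho\,dy,\qquad\int|\nabla u|^2=\int|\zeta|^2\,dy,\qquad
P:=\int|u|^{2+2p}=\int e^{-2y}\rho^{1+p}\,dy.
$$
For $n\geq3$, Hardy's inequality gives $\phi\in H^1(\R)$. For $n=2$ we only have $\phi'=\zeta\in L^2$. In both cases $|\widehat{\phi'}|\leq|\hat\zeta|$.

Throughout, $m\geq1$ is an upper bound for $M(u)$, $R\geq100$ is a parameter, and $\ell:=1/R$. On an interval $I$ of bounded length, H\"older's inequality gives
\begin{equation}\label{holder}
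\Bigl(\int_I\rho\Bigr)^2\lesssim m^{1-p}\int_I\rho^{1+p}\leq m\int_I\rho^{1+p}.
\end{equation}
Summing over unit intervals,
\begin{equation}\label{lo}
\iint_{|y_1-y_2|\leq2}e^{-2y_1}\rho(y_1)\rho(y_2)\,dy_1dy_2\lesssim mP.
\end{equation}

Both functionals are built from the kernel
$$
g(h):=\bigl(1-\sqrt{h/\ell}\bigr)^2,\qquad0<h\leq\ell.
$$
It satisfies $g(\ell)=g'(\ell)=0$ and
$$
0\leq-g'\leq\ell^{-1/2}h^{-1/2},\qquad g''=\tfrac12\ell^{-1/2}h^{-3/2},\qquad\int_0^\ell|g'|=1,\qquad\int_0^\ell g=\frac\ell6.
$$
Two integrations by parts show that
\begin{equation}\label{gamma}
\gamma(k):=2\int_0^\ell g(h)\cos(kh)\,dh=\frac2{k^2}\int_0^\ell(1-\cos kh)g''(h)\,dh,
\end{equation}
so that $0\leq\gamma\leq\ell/3$.

\begin{definition}[Dissipation]
We set
$$
[f]^2:=\int_0^\ell\|\delta_hf\|_{L^2(\R)}^2\,g''(h)\,dh,\qquad
K:=\int\gamma(k)|\hat\zeta(k)|^2\,dk,
$$
$$
\D:=[\phi]^2+\frac1m[q]^2+\ell P.
$$
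We also set $\sigma:=\max(p-\frac12,0)$ and $\eta:=m^pR^{-1+2\sigma/3}$.
\end{definition}

Thus $\sigma=\frac12$ for $n=2$, $\sigma=\frac16$ for $n=3$, and $\sigma=0$ for $n\geq4$. By \eqref{gamma} and Plancherel,
\begin{equation}\label{Kphi}
[\phi]^2=\int\gamma|\widehat{\phi'}|^2\leq K.
\end{equation}
Since $\int q\,dy=\int|u|^2/|x|\lesssim\|u\|_{H^1}^2$ and $q'=q+2\Re(\bar w\phi')$, we have $\|q\|_{W^{1,1}(\R)}\lesssim\|u\|_{H^1}^2$. In particular $\|\delta_hq\|_2^2\lesssim h\|u\|_{H^1}^4$. Hence $\D$ is locally bounded in time along a regular solution, which justifies absorbing small multiples of it.

The next lemma replaces the chain rule.

\begin{lemma}[Discrete chain rule]\label{chain}
For $a,b\in\C$, not both zero,
\begin{multline*}
(|b|^{2p}-|a|^{2p})\,\bar ab=\frac p{1+p}\bigl(|b|^{2+2p}-|a|^{2+2p}\bigr)\\
+O\Bigl((|a|^2+|b|^2)^{p-\frac12}\,\bigl||b|^2-|a|^2\bigr|\,|b-a|\Bigr).
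\end{multline*}
\end{lemma}

\begin{proof}
The error equals $\int_{|a|^2}^{|b|^2}(\bar ab-z)\,pz^{p-1}\,dz$. On the range of integration, $|\bar ab-z|\lesssim(|a|+|b|)|b-a|$. Since $0<p\leq1$, we also have
$$\bigl||b|^{2p}-|a|^{2p}\bigr|\leq\max(|a|,|b|)^{2p-2}\bigl||b|^2-|a|^2\bigr|.\qedhere$$
\end{proof}

\section{Overview of proof}

By Proposition \ref{standard}(iii), it suffices to prove the bounds in Theorems \ref{main} and \ref{mainfoc} for regular solutions, since radial $L^2$ data can be approximated by radial $H^2$ data of the same mass. Let $u$ be a regular solution. The two main propositions hold for every $R\geq100$.

\begin{proposition}[One-particle Morawetz estimate]\label{one}
There is a locally Lipschitz function $\Phi_1(t)$ with $|\Phi_1|\lesssim m$ such that, for almost every $t$,
$$
\partial_t\Phi_1=K+\frac{\mu\ell}{3(1+p)}P+O(\eta\D).
$$
\end{proposition}

The main terms here do not control the part $[q]^2$ of $\D$. That is the purpose of the second estimate.

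\begin{proposition}[Two-particle Morawetz estimate]\label{two}
There is a $C^1$ function $\Phi_2(t)$ with $|\Phi_2|\leq m^2$ such that
$$
\partial_t\Phi_2\geq[q]^2-Cm\bigl([\phi]^2+\ell P+\eta\D\bigr)-CT.
$$
Here $T:=0$ if $\mu=+1$, and
$$
T:=\int e^{-2y}\rho(y)^{1+p}\Bigl(\int_y^{y+2\ell}\rho\Bigr)dy\qquad\text{if }\mu=-1.
$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{standard}(i) we may assume $M\gtrsim1$, and we take $m:=\max(M,1)$. If $c_0>0$ is small enough, the two propositions and \eqref{Kphi} give
$$
\partial_t\Bigl(\Phi_1+\frac{c_0}m\Phi_2\Bigr)\geq(c-C\eta)\D.
$$
Choose $R:=C_0m^{p/(1-2\sigma/3)}$ with $C_0$ so large that $C\eta\leq c/2$. Integration in time gives $\int_\R\D\,dt\lesssim m$. As $P\leq R\D$, we obtain $S(u)\lesssim Rm$. The exponent $p/(1-2\sigma/3)$ equals $2/n$ for $n\geq4$, $3/4$ for $n=3$, and $3/2$ for $n=2$.
\end{proof}

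For $\mu=-1$ the two potential terms have the wrong sign. We control them as follows.

\begin{proposition}[Focusing potential terms]\label{foc}
Let $\mu=-1$ and $m:=\max(M(Q),1)$. Then
\begin{equation}\label{coercive}
\frac{\ell}{3(1+p)}P\leq\Bigl(\frac{e^{2\ell}M(u)}{M(Q)}\Bigr)^pK+CR^{-2/3}\D,
\end{equation}
and for every $L\geq1$,
\begin{equation}\label{Tbound}
T\lesssim L\ell P+(L^{-1}+\ell)\D.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{mainfoc}]
Now $m\sim1$, so $\eta\lesssim R^{-2/3}$. Take $R:=C_0\eps^{-3/2}$ with $C_0$ large. Then $\ell\leq\eps/4$, so the coefficient of $K$ in \eqref{coercive} is at most $1-c\eps$. Proposition \ref{one} and \eqref{Kphi} then give
$$
\partial_t\Phi_1\geq c\eps\bigl([\phi]^2+\ell P\bigr)-CR^{-2/3}\D.
$$
Taking $L$ to be a large constant in \eqref{Tbound}, we get from Proposition \ref{two} that
$$
\partial_t\Phi_2\geq\tfrac12[q]^2-C\bigl([\phi]^2+\ell P\bigr).
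$$
The constants in these two inequalities do not depend on $C_0$ once it is large. For a small constant $c_0$ it follows that
$$
\partial_t(\Phi_1+c_0\eps\Phi_2)\geq(c\eps-CR^{-2/3})\D\gtrsim\eps\D.
$$
Hence $\int_\R\D\,dt\lesssim\eps^{-1}$ and $S(u)\lesssim R\eps^{-1}\lesssim\eps^{-5/2}$.
\end{proof}

Propositions \ref{one} and \ref{two} are proved in Sections \ref{sec-err}--\ref{sec-two}, Proposition \ref{foc} in Section \ref{sec-foc}, and Proposition \ref{lower} in Section \ref{sec-lower}.

\section{Proof of the Morawetz estimates I. The error density}\label{sec-err}

In this section time is fixed and the equation is not used. For $|s|\leq2\ell$ define
$$
\rho_s:=\rho+\rho(\cdot+s),\qquad\alpha_s:=|\delta_s\rho|+|s|\rho_s,\qquad\beta_s:=|\delta_sw|+|s|\rho_s^{1/2},
$$
$$
\E_s:=\rho_s^{\,p-1/2}\alpha_s\beta_s,
$$
with $\E_s:=0$ where $\rho_s=0$. The density $\E_s$ bounds the errors produced by Lemma \ref{chain}. From the definitions,
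\begin{gather}
\alpha_s\lesssim\rho_s^{1/2}\beta_s,\qquad\beta_s\lesssim\rho_s^{1/2},\label{ab1}\\
\alpha_s\lesssim e^y|\delta_sq|+|s|\rho_s,\qquad\beta_s\lesssim e^y|\delta_s\phi|+|s|\rho_s^{1/2}.\label{ab2}
\end{gather}

We localize the dissipation by setting, for $j\in\Z$,
$$
d_j:=\ell e^{2j}\int_0^\ell\!\int_{j-5}^{j+5}\Bigl(|\delta_h\phi|^2+\frac1m|\delta_hq|^2\Bigr)dy\,g''(h)\,dh+\ell^2\int_{j-5}^{j+5}\rho^{1+p}\,dy.
$$
Then
\begin{equation}\label{sum}
\sum_je^{-2j}d_j\lesssim\ell\D.
\end{equation}
Replacing $u$ by $U_ju$ preserves the mass and turns $d_j$ into $d_0$. To bound an integral with weight $e^{-2y}$, it is therefore enough to bound it on $J:=[-2,2]$ in terms of $d:=d_0$ and then to apply \eqref{sum}. We write
$$
m_*:=\int_{-5}^5\rho\leq m,\qquad\Lambda:=C_1m\bigl(1+R^2d/m\bigr)^{1/3},
$$
where $C_1$ is a large constant.

\begin{lemma}[Local estimates]\label{local}
For $|s|\leq2\ell$ we have
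\begin{align}
\int_J\alpha_s^2&\lesssim(|s|/\ell)^{1/2}md,\label{L1}\\
\int_J\min(1,\rho_s)^p\beta_s^2&\lesssim\min\bigl\{(|s|/\ell)^{1/2}d,\ m\bigr\},\label{L2}\\
m_*\int_J\beta_s^2&\lesssim m\min(d,m),\label{L3}\\
\int_{J\cap\{\rho_s>\Lambda\}}\rho_s^2&\lesssim md,\label{L4}\\
\int_y^{y+2\ell}\rho&\lesssim\ell\Lambda\qquad(y\in J).\label{L5}
\end{align}
\end{lemma}

\begin{proof}
A step of length $|s|$ can be split into two steps of length $h$ and two of length $|s|/2-h$. Averaging over $h\in[|s|/6,|s|/3]$ gives
$$
\|\delta_sf\|_{L^2(-4,4)}^2\lesssim\frac1{|s|}\int_{|s|/6}^{|s|/3}\|\delta_hf\|^2_{L^2(-5,5)}\,dh.
$$
On this range $1/|s|\sim(|s|/\ell)^{1/2}\ell g''(h)$, so
\begin{equation}\label{modulus}
\|\delta_s\phi\|_{L^2(-4,4)}^2+\frac1m\|\delta_sq\|_{L^2(-4,4)}^2\lesssim(|s|/\ell)^{1/2}d.
\end{equation}
By \eqref{holder} we also have
\begin{equation}\label{mstar}
\ell^2m_*^2\lesssim md.
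\end{equation}
Since $\int\beta_s^2\lesssim m$ by \eqref{ab1}, the bounds \eqref{L2} and \eqref{L3} follow from \eqref{ab2}, \eqref{modulus} and \eqref{mstar}.

Next let $\tilde q(y):=R\int_y^{y+\ell}q$, so that $\tilde q'=R\delta_\ell q$. With all norms taken on $[-3,3]$, \eqref{modulus} gives
$$
\|\tilde q\|_1\lesssim m_*,\qquad\|\tilde q'\|_2^2\lesssim R^2md,\qquad\|q-\tilde q\|_2^2\lesssim md.
$$
By the Poincar\'e inequality and \eqref{mstar}, $\ell^2\|q\|_2^2\lesssim\ell^2m_*^2+md\lesssim md$. Together with \eqref{ab2} and \eqref{modulus}, this proves \eqref{L1}.

Finally, the one-dimensional Gagliardo--Nirenberg inequality gives
$$
\|\tilde q\|_\infty\lesssim\|\tilde q\|_1+\|\tilde q\|_1^{1/3}\|\tilde q'\|_2^{2/3}\lesssim m(1+R^2d/m)^{1/3},
$$
which implies \eqref{L5}. If $C_1$ is large, then at each point of $[-3,3]$ where $\rho>\Lambda/2$ we have $q\geq2\tilde q$, and hence $\rho\lesssim|q-\tilde q|$. Applying this to the larger of $\rho(y)$ and $\rho(y+s)$ proves \eqref{L4}.
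\end{proof}

We will use repeatedly that
\begin{equation}\label{elem}
(\Lambda/m)^{2\sigma}\lesssim R^{4\sigma/3}(1+d/m),\qquad(1+d/m)\min(d,m)\leq2d.
\end{equation}

\begin{corollary}[Error estimates]\label{errors}
For $|s|\leq2\ell$ we have
\begin{equation}\label{E1}
\int_\R e^{-2y}\E_s\,dy\lesssim(|s|/\ell)^{1/4}\eta\D.
\end{equation}
Moreover,
\begin{equation}\label{E2}
\int_J\rho^{2p}\lesssim(\eta R)^2(1+d/m).
\end{equation}
\end{corollary}

\begin{proof}
Recall that $\eta R=m^pR^{2\sigma/3}$. By \eqref{sum}, the first claim follows from
$$
\int_J\E_s\lesssim(|s|/\ell)^{1/4}m^pR^{2\sigma/3}d.
$$
We split $J$ into three regions.

Where $\rho_s\leq m$, \eqref{ab1} gives $\E_s\lesssim\rho_s^p\beta_s^2\leq m^p\min(1,\rho_s)^p\beta_s^2$, and we apply \eqref{L2}.

Where $m<\rho_s\leq\Lambda$, we have $\rho_s^{p-1/2}\leq m^{p-1/2}(\Lambda/m)^\sigma$ and $\min(1,\rho_s)=1$. By Cauchy--Schwarz, \eqref{L1} and \eqref{L2}, this region contributes at most a constant times
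$$
m^{p-1/2}(\Lambda/m)^\sigma\,(|s|/\ell)^{1/4}(md)^{1/2}\min(d,m)^{1/2}.
$$
This is acceptable by \eqref{elem}.

Where $\rho_s>\Lambda$, we have $\E_s\lesssim\rho_s^p\alpha_s\leq m^{p-1}\rho_s\alpha_s$, and we apply Cauchy--Schwarz, \eqref{L1} and \eqref{L4}.

For \eqref{E2} we split according to the size of $\rho$ in the same way. On the three regions, $\rho^{2p}$ is bounded by $m^{2p}$, by $m^{2p-1}(\Lambda/m)^{2\sigma}\rho$, and by $m^{2p-2}\rho^2$, respectively. Now use \eqref{elem} and the case $s=0$ of \eqref{L4}.
\end{proof}

\section{Proof of the Morawetz estimates II. The one-particle formula}\label{sec-one}

We now prove Proposition \ref{one}. Define
$$
a(t,h):=\Im\langle u,U_hu\rangle=\int\sin(kh)|\hat w(k)|^2\,dk,
$$
$$
\Phi_1(t):=\lim_{h_0\downarrow0}\int_{h_0}^\ell\frac{g(h)}{\sinh h}\,a(t,h)\,dh.
$$
The function $hg(h)/\sinh h$ is decreasing and takes values in $[0,1]$. By the second mean value theorem, the integrals $\int_{h_0}^\ell g(h)\sin(kh)/\sinh h\,dh$ are therefore bounded uniformly in $h_0$, $k$ and $\ell$. Hence the limit exists by dominated convergence, and $|\Phi_1|\lesssim m$.

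Since $U_h$ is unitary with inverse $U_{-h}$, equation \eqref{nls} gives
$$
\partial_ta=\Re\bigl\langle-\Delta u+\mu F(u),\ U_hu-U_{-h}u\bigr\rangle.
$$
As $\nabla U_hu=e^hU_h\nabla u$, the Laplacian contributes
$$
2\sinh h\ \Re\langle\nabla u,U_h\nabla u\rangle=2\sinh h\int\cos(kh)|\hat\zeta(k)|^2\,dk.
$$
The nonlinearity contributes $\mu$ times
$$
e^{nh/2}\int\bigl(|u(x)|^{2p}-|u(e^hx)|^{2p}\bigr)\Re\bigl(\overline{u(x)}u(e^hx)\bigr)\,dx.
$$
We apply Lemma \ref{chain} to the two values
$$
u(x)=e^{-ny/2}w(y),\qquad u(e^hx)=e^{-ny/2}e^{-nh/2}w(y+h).
$$
They differ by $O(e^{-ny/2}\beta_h)$, and their squared moduli differ by $O(e^{-ny}\alpha_h)$. The last integral, with its prefactor, therefore equals
$$
\frac p{1+p}e^{nh/2}(1-e^{-nh})P+O\Bigl(\int e^{-2y}\E_h\,dy\Bigr).
$$
By \eqref{E1} we conclude that
$$
\partial_ta=2\sinh h\int\cos(kh)|\hat\zeta|^2\,dk+\frac{2\mu p}{1+p}\sinh\Bigl(\frac{nh}2\Bigr)P+O\bigl((h/\ell)^{1/4}\eta\D\bigr).
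$$
After multiplication by $g(h)/\sinh h$, each term is integrable on $(0,\ell)$, locally uniformly in $t$. We may thus integrate in $h$ and $t$ and let $h_0\to0$. The first term gives $K$ and the third gives $O(\eta\D)$. Since $np=2$ and $\int g=\ell/6$, the second gives
$$
\frac{\mu\ell}{3(1+p)}P+O(\ell^3P).
$$
As $\ell^3P\leq\ell^2\D\leq\eta\D$, Proposition \ref{one} follows.

\section{Proof of the Morawetz estimates III. The two-particle formula}\label{sec-two}

In this section we prove Proposition \ref{two}.

\subsection{The functional}

Let $v(r):=r^{(n-1)/2}u(r)=r^{-1/2}w(\log r)$, so that $|v|^2=q(\log r)$. This function solves
$$
iv_t+v_{rr}=V(r)v,\qquad V(r):=r^{-2}\Bigl(\frac{(n-1)(n-3)}4+\mu\rho(\log r)^p\Bigr).
$$
Hence $\Psi(r_1,r_2):=v(r_1)v(r_2)$ solves
$$
i\Psi_t+\Delta\Psi=W\Psi,\qquad W:=V(r_1)+V(r_2),
$$
on the quadrant $r_1,r_2>0$. We use polar coordinates centered on the diagonal,
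$$
r_1=\tau\cos(\tfrac\pi4-\theta),\qquad r_2=\tau\cos(\tfrac\pi4+\theta),
$$
in which $\Psi$ is even in $\theta$. With $y_i:=\log r_i$ we have
$$
y_1-y_2=\lambda(\theta):=\int_0^{2\theta}\sec z\,dz,\qquad\partial_\theta y_1=\frac{r_2}{r_1},\qquad\partial_\theta y_2=-\frac{r_1}{r_2}.
$$
On the sector $\Sigma:=\{|\theta|\leq\frac15\}$ we have $|y_1-y_2|\leq\frac12$, so both ratios $r_1/r_2$ and $r_2/r_1$ lie in $[\frac12,2]$.

Fix a smooth even function $0\leq\psi_0\leq1$ which is supported in $[-\frac16,\frac16]$ and equals $1$ near $0$, and set $\psi(\theta):=\sgn(\theta)\psi_0(\theta)$. For $0<h\leq\ell$, a superscript $\pm$ denotes evaluation at $(\tau,\theta\pm h/2)$. Define
$$
b(t,h):=\iint\psi(\theta)\Im\bigl(\overline{\Psi^-}\Psi^+\bigr)\,dr_1dr_2,\qquad
\Phi_2(t):=\int_0^\ell|g'(h)|\,b(t,h)\,dh.
$$
Since $\Psi\in C^1_tL^2$ and $\|\Psi\|_2^2\leq m^2$, the function $\Phi_2$ is $C^1$ and $|\Phi_2|\leq m^2$.

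The rotation by the angle $h$ shifts the logarithmic variables by
$$
s_1:=y_1^+-y_1^-,\qquad s_2:=y_2^--y_2^+.
$$
These lie in $[h/2,2h]$, but they depend on $\theta$. The next lemma removes this dependence.

\begin{lemma}[Change of variables]\label{cov}
Let $G_s(y)$ and $H(y)$ be nonnegative measurable functions, and let $|\kappa|\leq2$. For either choice of sign,
\begin{multline*}
\int_0^\ell\iint_{|\theta|\leq1/6}G_{s_1}(y_1^-)H(y_2^\pm)\,\frac{dr_1dr_2}{\tau^2}\,\frac{dh}{h^\kappa}\\
\lesssim\int_0^{2\ell}\iint_{|y_1-y_2|\leq1}G_s(y_1)H(y_2)\,dy_1dy_2\,\frac{ds}{s^\kappa}.
\end{multline*}
The same bound holds with $G_{s_2}(y_2^+)H(y_1^\pm)$ on the left.
\end{lemma}

\begin{proof}
Rotations preserve area, so $\tau^{-2}dr_1dr_2\sim dy_1^\pm dy_2^\pm$. Use the pair $(y_1^\pm,y_2^\pm)$ whose sign is that of the argument of $H$. With this pair fixed, $s_1$ is a function of $h$ that vanishes at $0$ and has derivative in $[\frac12,2]$. We change variables from $h$ to $s=s_1$. In the case of the plus sign we then translate $y_1^+$ to $y_1^-=y_1^+-s$. The last assertion follows by the reflection $\theta\mapsto-\theta$.
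\end{proof}

Rotations commute with $\Delta$, so
$$
\partial_t\Im\bigl(\overline{\Psi^-}\Psi^+\bigr)=\Re\bigl(\overline{\Psi^-}\Delta\Psi^+-\Psi^+\Delta\overline{\Psi^-}\bigr)-(W^+-W^-)\Re\bigl(\overline{\Psi^-}\Psi^+\bigr).
$$
The radial part of the Laplacian integrates to zero against $\psi(\theta)$. The angular part equals $2\tau^{-2}\partial_\theta\partial_h\Re(\overline{\Psi^-}\Psi^+)$. Integrating by parts in $\theta$, we find $\partial_tb=2\partial_hZ+Y$, where
\begin{align*}
Z(h)&:=\iint\psi'(\theta)\Bigl(|\Psi|^2-\Re\bigl(\overline{\Psi^-}\Psi^+\bigr)\Bigr)\frac{d\tau}\tau\,d\theta,\\
Y(h)&:=-\iint\psi(\theta)(W^+-W^-)\Re\bigl(\overline{\Psi^-}\Psi^+\bigr)\,dr_1dr_2.
\end{align*}
Here $\psi'$ is twice the Dirac mass at $0$ plus a smooth function $\omega$ supported in $[-\frac16,\frac16]$.

To justify this calculation, note first that $\Psi$ is locally $H^2$. By \eqref{lo} and the identity $v_r=r^{-1/2}(\phi'+\phi/2)$, both $\nabla\Psi$ and $\Psi/\tau$ lie in $L^2(\Sigma)$, so no boundary terms arise at $\tau=0$ or $\tau=\infty$. The integrand of $Y$ has integral $O(mP)$ in absolute value. The same facts, together with $q\in W^{1,1}$ and \eqref{dirac} below, show that $Z$ is Lipschitz in $h$, with $Z(0)=0$. We may therefore integrate by parts in $h$, and we obtain
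\begin{equation}\label{phi2}
\partial_t\Phi_2=2\int_0^\ell g''Z\,dh+\int_0^\ell|g'|Y\,dh.
\end{equation}

\subsection{The kinetic term}

On the diagonal $\Psi^-=\Psi^+$, by evenness. Hence the Dirac mass contributes to $Z(h)$ exactly
\begin{equation}\label{dirac}
2\int q(y)^2\,dy-2\int q(y)\,q\bigl(y+\lambda(h/2)\bigr)\,dy=\|\delta_{\lambda(h/2)}q\|_2^2.
\end{equation}
The map $h\mapsto\lambda(h/2)$ has derivative in $[1,2]$, and $g''$ is decreasing. So \eqref{dirac} contributes at least $[q]^2$ to \eqref{phi2}.

For the part involving $\omega$, write
$$
|\Psi|^2-\Re\bigl(\overline{\Psi^-}\Psi^+\bigr)=\Bigl(|\Psi|^2-\tfrac12|\Psi^+|^2-\tfrac12|\Psi^-|^2\Bigr)+\tfrac12|\Psi^+-\Psi^-|^2.
$$
In the first term we move the second difference onto $\omega$. By \eqref{lo} this term contributes $O(h^2mP)$ to $Z$, and hence $O(\ell mP)$ to \eqref{phi2}. For the second term we have
$$
|\Psi^+-\Psi^-|^2\lesssim\tau^{-2}\bigl(\beta_{s_1}(y_1^-)^2\rho(y_2^-)+\beta_{s_2}(y_2^+)^2\rho(y_1^+)\bigr).
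$$
By Lemma \ref{cov}, \eqref{ab2} and \eqref{lo}, its contribution to \eqref{phi2} is at most a constant times
$$
\int_0^{2\ell}\bigl(m\|\delta_s\phi\|_2^2+s^2mP\bigr)\ell^{-1/2}s^{-3/2}\,ds\lesssim m\bigl([\phi]^2+\ell P\bigr).
$$
In the last step we used $\|\delta_s\phi\|_2\leq2\|\delta_{s/2}\phi\|_2$. Altogether,
\begin{equation}\label{kinetic}
2\int_0^\ell g''Z\,dh\geq[q]^2-Cm\bigl([\phi]^2+\ell P\bigr).
\end{equation}

\subsection{The potential term}

By the reflection $\theta\mapsto-\theta$, the two summands of $W$ contribute equally to $Y$. From now on we use $(y_1,y_2):=(y_1^-,y_2^-)$ as variables of integration, and all integrals are over the region $|\theta|\leq\frac16$. We have
$$
\overline{\Psi^-}\Psi^+\,dr_1dr_2=e^{(s_2-s_1)/2}\,\overline{w(y_1)}w(y_1^+)\,\overline{w(y_2)}w(y_2^+)\,dy_1dy_2,
$$
$$
V(r_1^+)-V(r_1^-)=\mu e^{-2y_1}\delta_{s_1}(\rho^p)(y_1)+O\bigl(he^{-2y_1}(1+\rho_{s_1}(y_1)^p)\bigr).
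$$
Replacing the factor $e^{(s_2-s_1)/2}$ by $1$, and dropping the $O(\cdot)$ term, changes $Y$ by at most a constant times
$$
h\iint e^{-2y_1}\bigl(\rho_{s_1}+\rho_{s_1}^{1+p}\bigr)(y_1)\,\bigl(\rho(y_2)+\rho(y_2^+)\bigr)\,dy_1dy_2.
$$
By Lemma \ref{cov} and \eqref{lo}, this contributes $O(\ell mP)$ to \eqref{phi2}.

In what remains we insert
\begin{align*}
\delta_{s_1}(\rho^p)(y_1)\,\overline{w(y_1)}w(y_1^+)&=\tfrac p{1+p}\delta_{s_1}(\rho^{1+p})(y_1)+O\bigl(\E_{s_1}(y_1)\bigr),\\
\overline{w(y_2)}w(y_2^+)&=\rho(y_2)+O\bigl(\rho(y_2)^{1/2}\beta_{s_2}(y_2^+)\bigr).
\end{align*}
The first of these is Lemma \ref{chain}. Since $|\delta_s(\rho^{1+p})|\lesssim\rho_s^p\alpha_s$, we obtain
\begin{equation}\label{Y}
\int_0^\ell|g'|Y\,dh=\int_0^\ell|g'|\Bigl(-\frac{2\mu p}{1+p}N+O(X_1+X_2)\Bigr)dh+O(\ell mP),
\end{equation}
where
\begin{align*}
N&:=\iint\psi(\theta)e^{-2y_1}\,\delta_{s_1}(\rho^{1+p})(y_1)\,\rho(y_2)\,dy_1dy_2,\\
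X_1&:=\iint e^{-2y_1}\E_{s_1}(y_1)\bigl(\rho(y_2)+\rho(y_2^+)\bigr)\,dy_1dy_2,\\
X_2&:=\iint e^{-2y_1}\rho_{s_1}(y_1)^p\alpha_{s_1}(y_1)\,\rho(y_2)^{1/2}\beta_{s_2}(y_2^+)\,dy_1dy_2.
\end{align*}

Lemma \ref{cov} and \eqref{E1} give $\int|g'|X_1\,dh\lesssim m\eta\D$.

For $X_2$, consider the portion $|y_1|\leq\frac12$, on which all four points $y_i^\pm$ lie in $J$. Apply Cauchy--Schwarz in $(h,y_1,y_2)$, with $\alpha_{s_1}(y_1)\rho(y_2)^{1/2}$ as one factor, and then apply Lemma \ref{cov} to each of the two resulting integrals. This portion of $\int|g'|X_2\,dh$ is then at most a constant times
$$
\Bigl(m_*\sup_s\int_J\alpha_s^2\Bigr)^{1/2}\Bigl(\int_J\rho^{2p}\cdot\sup_s\int_J\beta_s^2\Bigr)^{1/2}.
$$
By \eqref{L1}, \eqref{L3}, \eqref{E2} and \eqref{elem}, this is
$$
\lesssim\Bigl(md\cdot(\eta R)^2(1+d/m)\cdot m\min(d,m)\Bigr)^{1/2}\lesssim m\eta Rd.
$$
Summing with \eqref{sum}, we get $\int|g'|X_2\,dh\lesssim m\eta\D$.

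It remains to treat $N$. Fix $h$ and $y_2$. As a function of $y_1$,
$$
\psi(\theta)e^{-2y_1}=\sgn(y_1-y_*)f(y_1),\qquad y_*:=y_2-\lambda(h/2),
$$
where $f\geq0$ is smooth, is supported in $|y_1-y_2|\leq\frac12$, and obeys $|f|+|f'|\lesssim e^{-2y_1}$. The map
$$
y_1\mapsto y_1^+=\log(e^{y_1}\cos h+e^{y_2}\sin h)
$$
moves points by $O(h)$, has derivative $1+O(h)$, and sends $y_*$ to $y_2$. Changing variables in the term containing $\rho(y_1^+)^{1+p}$, we see that the $y_1$ integral in $N$ equals
$$
\int\bigl(\sgn(y-y_2)-\sgn(y-y_*)\bigr)f\rho^{1+p}\,dy+O(hP)=-2\int_{y_*}^{y_2}f\rho^{1+p}\,dy+O(hP).
$$
The error contributes $O(\ell mP)$ to \eqref{Y}. When $\mu=+1$ the main term makes a nonnegative contribution. When $\mu=-1$ its contribution is $O(T)$, because $y_2-y_*\leq2\ell$. Thus
$$
\int_0^\ell|g'|Y\,dh\geq-Cm(\ell P+\eta\D)-CT.
$$
Together with \eqref{phi2} and \eqref{kinetic}, this proves Proposition \ref{two}.

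\section{Proof of the focusing estimates}\label{sec-foc}

We now prove Proposition \ref{foc}. Here $m\sim1$, so $\Lambda\sim(1+R^2d)^{1/3}$.

For \eqref{coercive} we apply the sharp Gagliardo--Nirenberg inequality to an average of dilates of $u$. Let
$$
\tilde u:=\frac3\ell\int_{-\ell}^\ell g(|h|)\,e^{-h}U_hu\,dh,\qquad\tilde P:=\int|\tilde u|^{2+2p}.
$$
The weight $3g(|h|)/\ell$ has integral $1$, so $M(\tilde u)\leq e^{2\ell}M(u)$. Since $\nabla(e^{-h}U_hu)=U_h\nabla u$ and $0\leq3\gamma/\ell\leq1$,
$$
\int|\nabla\tilde u|^2=\int\Bigl(\frac{3\gamma}\ell\Bigr)^2|\hat\zeta|^2\,dk\leq\frac3\ell K.
$$
By Proposition \ref{standard}(iv), \eqref{coercive} holds with $\tilde P$ in place of $P$ and with no error term. By convexity and Cauchy--Schwarz,
$$
P-\tilde P\lesssim\int|u|^{1+2p}|u-\tilde u|\lesssim P^{1/2}\sup_{|h|\leq\ell}\Bigl(\int e^{-2y}\rho_h^p\beta_h^2\,dy\Bigr)^{1/2}.
$$
We use \eqref{L2} where $\rho_h\leq\Lambda$, and \eqref{ab1} and \eqref{L4} where $\rho_h>\Lambda$. This gives
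$$
\int_J\rho_h^p\beta_h^2\lesssim\Lambda\min(d,1)+d\lesssim R^{2/3}d.
$$
By \eqref{sum} and $P\leq R\D$, it follows that
$$
\ell(P-\tilde P)\lesssim\ell\,(R\D)^{1/2}(R^{-1/3}\D)^{1/2}=R^{-2/3}\D,
$$
and \eqref{coercive} is proved.

For \eqref{Tbound}, let $T_0$ be the portion of $T$ with $y\in J$. By \eqref{L5} and the mass bound,
$$
T_0\lesssim\min(\ell\Lambda,1)\int_J\rho^{1+p}.
$$
If $\Lambda\leq2C_1mL$, this is $O(L\ell\int_J\rho^{1+p})$. Otherwise $\Lambda^3\lesssim R^2d$, and \eqref{L4} gives $\int_J\rho^{1+p}\lesssim\Lambda+d$. In that case
$$
T_0\lesssim\ell\Lambda^2+d\lesssim\ell L^{-1}\Lambda^3+d\lesssim(L^{-1}+\ell)Rd.
$$
Summing with \eqref{sum} proves \eqref{Tbound}.

\section{Proof of the lower bounds}\label{sec-lower}

Finally we prove Proposition \ref{lower}. Take $u(0)=\kappa Q$ with $\kappa>0$, and with $\kappa<1$ in the focusing case. This datum is real, smooth and exponentially decaying, so the virial identity (see \cite{caz}) gives
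$$
\int|x|^2|u(t)|^2=\kappa^2\int|x|^2Q^2+8Et^2,
$$
where
$$
E:=\frac{\kappa^2}2\int|\nabla Q|^2+\frac{\mu\kappa^{2+2p}}{2+2p}\int Q^{2+2p}.
$$
As long as $Et^2\lesssim\kappa^2$, half of the mass lies in a ball of radius $O(1)$. H\"older's inequality then gives $P(t)\gtrsim\kappa^{2+2p}$.

If $\mu=+1$ and $\kappa\geq1$, then $E\lesssim\kappa^{2+2p}$, so this lower bound holds for $|t|\leq\kappa^{-p}$. Hence $S(u)\gtrsim\kappa^{2+p}\sim M(u)^{1+1/n}$.

If $\mu=-1$ and $\kappa^2=1-\eps$, then the case of equality in Proposition \ref{standard}(iv) gives $E=\frac12\kappa^2(1-\kappa^{2p})\int|\nabla Q|^2\lesssim\eps$. The lower bound holds for $|t|\leq\eps^{-1/2}$, and so $S(u)\gtrsim\eps^{-1/2}$.

\begin{thebibliography}{99}

\bibitem{caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes in Mathematics \textbf{10}, American Mathematical Society, 2003.

\bibitem{cgt} J. Colliander, M. Grillakis, N. Tzirakis, \emph{Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. \textbf{62} (2009), 920--968.

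\bibitem{ckstt} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. \textbf{57} (2004), 987--1014.

\bibitem{d3} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d\geq3$}, J. Amer. Math. Soc. \textbf{25} (2012), 429--463.

\bibitem{d2} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$}, Duke Math. J. \textbf{165} (2016), 3435--3516.

\bibitem{d1} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=1$}, Amer. J. Math. \textbf{138} (2016), 531--569.

\bibitem{df} B. Dodson, \emph{Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state}, Adv. Math. \textbf{285} (2015), 1589--1618.

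\bibitem{dm} T. Duyckaerts, F. Merle, \emph{Scattering norm estimate near the threshold for energy-critical focusing semilinear wave equation}, arXiv:0807.2916.

\bibitem{dmr} T. Duyckaerts, F. Merle, S. Roudenko, \emph{Maximizers for the Strichartz norm for small solutions of mass-critical NLS}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{10} (2011), 427--476.

\bibitem{it} M. Ifrim, D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations: Part I}, Forum Math. Pi \textbf{11} (2023), e31.

\bibitem{ktv} R. Killip, T. Tao, M. Visan, \emph{The cubic nonlinear Schr\"odinger equation in two dimensions with radial data}, J. Eur. Math. Soc. \textbf{11} (2009), 1203--1258.

\bibitem{kv} R. Killip, M. Visan, \emph{Nonlinear Schr\"odinger equations at critical regularity}, Clay Math. Proc. \textbf{17} (2013), 325--437.

\bibitem{kvz} R. Killip, M. Visan, X. Zhang, \emph{The mass-critical nonlinear Schr\"odinger equation with radial data in dimensions three and higher}, Anal. PDE \textbf{1} (2008), 229--266.

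\bibitem{ls} B. Liu, A. Soffer, \emph{The large time asymptotics of nonlinear multichannel Schr\"odinger equations}, arXiv:2501.07732.

\bibitem{ma} Z. Ma, \emph{Scattering norm estimate near the threshold for the energy-subcritical NLS}, arXiv:2509.01505.

\bibitem{pv} F. Planchon, L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 261--290.

\bibitem{soffer} A. Soffer, \emph{Monotonic local decay estimates}, arXiv:1110.6549.

\bibitem{tvz} T. Tao, M. Visan, X. Zhang, \emph{Global well-posedness and scattering for the defocusing mass-critical nonlinear Schr\"odinger equation for radial data in high dimensions}, Duke Math. J. \textbf{140} (2007), 165--202.

\bibitem{vilela} M. Vilela, \emph{Regularity of solutions to the free Schr\"odinger equation with radial initial data}, Illinois J. Math. \textbf{45} (2001), 361--370.

\bibitem{wang} J. Wang, \emph{A new proof of global well-posedness for the mass-critical nonlinear Schr\"odinger equation and its extension to Hamiltonian systems}, arXiv:2611.41180.

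\bibitem{weinstein} M. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. \textbf{87} (1983), 567--576.

\end{thebibliography}
\end{document}
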